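\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\LL}{{\mathscr L}}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{Aging and localization for a string of trap walkers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a half-infinite chain of particles on $\bb Z$, pinned at one end, in which consecutive particles stay at distance one and each particle moves as a trap model with its own i.i.d.\ inverse-gamma depths. This is a Glauber dynamics for the log-gamma directed polymer. We obtain the scaling limit of the dynamics started from the flat configuration. If lengths are measured in units of $(\log t)^3$ and heights in units of $(\log t)^2$, the string at times $t^s$, $s>0$, converges to a self-similar process of local geodesics of the directed landscape. The limit is a deterministic function of the landscape, so the string ages logarithmically and is localized by the disorder. For strings of finite length we obtain the limit from every continuous initial profile.
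\end{abstract}

\maketitle

\section{Introduction}

Trap models describe aging by means of a single particle, which stands for the whole state of a glassy system and wanders among wells of random depth \cite{Bou}. For one particle much is known. The walk on $\bb Z$ converges to a singular diffusion \cite{FIN}, and on many other graphs it ages according to the arcsine law \cite{BC}. In the time scale of the deepest wells, Jara, Landim and Teixeira \cite{JLT} proved that the $K$-process of \cite{FM} is the limit on a wide class of graphs. Later work has reached fractal and critical graphs \cite{CHK,Noda}, log-correlated landscapes \cite{CGL,CLMS} and the Metropolis dynamics of the random energy model \cite{CW,Gay}.

In these examples the traps are single sites, or small clusters, of the state space. The question behind them is what takes their place in a spatially extended system with local dynamics. There a trap is a collective state, and it can be left in many ways.

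The standard example is an elastic string in a random medium. Huse and Henley \cite{HH} predicted that barriers scale like the fluctuations of the free energy. At time $t$ the string should then be relaxed up to the length $(\log t)^3$ and displaced by $(\log t)^2$; see also \cite{FH}. This was supported by non-rigorous arguments in \cite{MDK}, while the simulations of \cite{KRG} led to a competing conjecture \cite{MG}. The rigorous results on polymer dynamics that we know of concern homogeneous media, as in \cite{CLMST,CMT}. A scaling theory of activated aging exists for one particle in a Brownian potential \cite{Sin,Gol,LMF}. In this article we establish such a theory for the string.

Let $\bb L=\{(i,y)\in\bb Z^2: i+y \text{ even}\}$. Fix $\alpha>0$ and let $\{W(u):u\in\bb L\}$ be i.i.d.\ variables with density
\[
\Gamma(\alpha)^{-1}\,w^{-\alpha-1}e^{-1/w}\;,\qquad w>0\;.
\]
For $\alpha<1$ these depths belong to the class considered in \cite{JLT}. A configuration is a sequence $\eta=(\eta_i:i\ge0)$ with $\eta_0=0$ and $|\eta_{i+1}-\eta_i|=1$. The $i$-th particle leaves its position at rate $1/W(i,\eta_i)$ whenever its neighbors allow it. Thus the generator is
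\begin{equation}\label{gen}
(\mathfrak A f)(\eta)\;=\;\sum_{i\ge1}\frac{\mathbf 1\{\eta_{i-1}=\eta_{i+1}\}}{W(i,\eta_i)}\,[f(\eta^i)-f(\eta)]\;,
\end{equation}
where $\eta^i$ is obtained by replacing $\eta_i$ with $2\eta_{i-1}-\eta_i$. We denote by $X_t$ the process started from the flat configuration $\eta_i=i \bmod 2$.

\medskip\noindent{\bf Heuristics.} In the scale where lengths are of order $N$ and heights of order $N^{2/3}$, the free energy of a path is $N^{1/3}$ times its length in the directed landscape of \cite{DOV}. Traps should therefore be the local maxima of this length, and a trap of depth $s$ should retain the string for a time $\exp\{\sigma sN^{1/3}\}$, for some constant $\sigma$. A scaling limit requires four facts.
\begin{enumerate}
\item Structures much smaller than $N$ do not retain the string for so long.
\item The string has no choice when it leaves a trap. Since the dynamics is monotone, this holds if the barrier towards higher paths differs from the barrier towards lower paths.
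\item The infinitely many jumps made as $s\downarrow0$ leave no trace of the microscopic details.
\item Remote parts of the string have no influence, although a single jump may move an arbitrarily long piece.
\end{enumerate}
The second point is the most delicate. A small force should lower one barrier and raise the other. But it does nothing if the top of the barrier is a path infinitesimally close to the trap, and paths of any given cost exist that close. We show that a crossing can always be rearranged so as to avoid them. The last two points follow from monotonicity and from the invariance of the landscape under affine maps.

The pinned end is used in the last point, and we leave open the limit of a string which is infinite in both directions. The law of the depths matters only through the two equilibrium results (P1), (P2) below and through their moments. These results are expected, but not known, for general depths.

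\smallskip
The article is organized as follows. Section \ref{s2} contains the statements. Section \ref{s3} collects equilibrium estimates, which are used in Section \ref{s4} to bound the relaxation time of short pieces. Section \ref{s5} examines the traps of the landscape, and in Section \ref{s6} we prove that the two barriers of a trap are different. Finite strings are treated in Section \ref{s7} and the half-line in Section \ref{s8}.

\section{Notation and results}\label{s2}

A \emph{pair} $(u,v)$ consists of points $u=(i,y)$, $v=(i',y')$ of $\bb L$ with $i<i'$ and $|y'-y|\le i'-i$. Its length is $\ell=i'-i$, its slope is $(y'-y)/\ell$, and its chord is the affine function through $u$ and $v$. Give the weight $\prod_{i<j\le i'}W(j,\eta_j)$ to each configuration joining $u$ to $v$. Let $Z(u,v)$ be the total weight, let $F=\log Z$, and let $\mu_{u,v}$ be the normalized measure. This is the log-gamma polymer \cite{Sep}. It is reversible for the dynamics \eqref{gen} with ends frozen at $u$ and $v$.

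We realize all these dynamics with two Poisson clocks of rate $1/W(u)$ at each point $u$, one for upward and one for downward jumps. This coupling preserves the pointwise order of configurations, even if their ends are different. Since $1/W$ has all moments, the usual path counting shows that the history of a particle up to a given time depends on finitely many clocks. Hence $X_t$ is well defined, and it is the limit of finite strings.

\smallskip\noindent{\bf The directed landscape.} This is a random continuous function $\LL(p,r;q,r')$, defined for $r<r'$, with the following properties \cite{DOV}.
\begin{itemize}
\item[(L1)] $\LL(p,r;q,r'')=\max_z\{\LL(p,r;z,r')+\LL(z,r';q,r'')\}$ for $r<r'<r''$. Disjoint intervals $(r,r')$ are independent, and each $\LL(p,r;q,r')$ has a law with full support. The function $(p,q)\mapsto\LL(p,r;q,r')$ is supermodular.
\item[(L2)] The law of $\LL$ is invariant under translations, under the two reflections, and under $\LL\mapsto a^{-1}\LL(a^2p,a^3r;a^2q,a^3r')$. The law of $\LL+(q-p)^2/(r'-r)$ is invariant under the shears $(p,q)\mapsto(p+br,q+br')$.
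\item[(L3)] For $r,r'$ in a bounded interval and an a.s.\ finite $C_*$,
\[
\Big|\LL(p,r;q,r')+\frac{(q-p)^2}{r'-r}\Big|\;\le\;C_*\,(r'-r)^{1/4}\log^2(2+|p|+|q|)\;.
\]
\item[(L4)] If $h$ is continuous on a compact interval $I$, the increments of $q\mapsto\max_{p\in I}\{h(p)+\LL(p,r;q,r')\}$ are, on compact sets, absolutely continuous with respect to a Brownian motion \cite{SV}.
\end{itemize}
Property (L3) is a weak form of \cite[Corollary 10.7]{DOV}.

A \emph{path} is a continuous function $x$ on a compact interval, and $\|x\|$ is its uniform norm. Its \emph{length} is
\[
|x|\;=\;\inf\sum_k\LL(x(r_{k-1}),r_{k-1};x(r_k),r_k)\;,
\]
where the infimum runs over all partitions of the interval. A \emph{geodesic} is a path whose length equals the value of $\LL$ at its ends. Geodesics exist between any two points, and the geodesic between two fixed points is a.s.\ unique \cite{DOV}. Length is additive under concatenation and upper semicontinuous. By (L1),
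\begin{equation}\label{mod}
|x\vee y|+|x\wedge y|\;\ge\;|x|+|y|\;.
\end{equation}
By (L3), for ends in a bounded set, the sets $\{|x|\ge a\}$ are bounded and uniformly H\"older continuous. They are therefore compact.

Take the interval $[0,1]$ with fixed ends, and let $m$ be a power of two. The \emph{$m$-skeleton} of $x$ is the vector $(x(k/m):0<k<m)$, and $H_m$ denotes the sum above for the corresponding partition. The \emph{interpolation} of a skeleton by geodesics has length $H_m$. By (L3), it lies within $Cm^{-1/2}$ of the linear interpolation if the skeleton stays in a bounded set. By (L1) and (L3), on $\{H_m\ge-a\}$ all coordinates are bounded by $C\sqrt{1+|a|}$, uniformly in $m$.

\smallskip\noindent{\bf Equilibrium results.} There are a smooth even function $\varphi$ on $(-1,1)$ with $\varphi''<0$ \cite{Sep}, and constants $\sigma,\varrho>0$, for which the following holds. Write $\bar F(u,v)=\ell\,\varphi(\text{slope})$ and $a_N=\sigma N^{1/3}$.
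\begin{itemize}
\item[(P1)] \cite[Theorems 3.6 and 3.8]{BSS} For pairs with slope in $[-\frac12,\frac12]$ and for $a\ge0$,
\[
\bb P\big[\,|F(u,v)-\bar F(u,v)|>a\ell^{1/3}\big]\;\le\;Ce^{-ca}\;.
\]
\item[(P2)] \cite{Zha} The interpolated field
\[
\LL_N(p,r;q,r')=a_N^{-1}\big\{F\big((Nr,\varrho N^{2/3}p),(Nr',\varrho N^{2/3}q)\big)-N(r'-r)\varphi(0)\big\}
\]
converges in law to $\LL$, uniformly on compact sets.
\end{itemize}
The parametrization in \cite{Zha} moves the points by $O(N^{2/3})$ along the string, which does not affect the limit. We omit integer parts when they are harmless. The rescaled configuration is $\hat\eta(r)=\eta_{Nr}/(\varrho N^{2/3})$, and a sequence of times $t_N$ has \emph{exponent} $s$ if $a_N^{-1}\log t_N\to s$.

\smallskip\noindent{\bf Traps.} Fix an interval and two ends. A \emph{trap} is a strict local maximum of the length, in the uniform norm, among paths with these ends. An \emph{$\epsilon$-chain} is a finite sequence of paths in which consecutive elements are at distance at most $\epsilon$. A path is \emph{linked} to a set $\mc Y$ inside a set $\mc K$ if, for every $\epsilon>0$, some $\epsilon$-chain in $\mc K$ leads from it to $\mc Y$. For a trap $\gamma$ let $\mc Y_\gamma=\{y\ne\gamma:|y|\ge|\gamma|\}$, a compact set. The \emph{depth} of $\gamma$ is
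\[
D(\gamma)=\inf\big\{d:\ \gamma\text{ is linked to }\mc Y_\gamma\text{ inside }\{x:|x|\ge|\gamma|-d\}\big\}\in(0,\infty]\;.
\]
Define the barriers $B^+(\gamma)$ and $B^-(\gamma)$ in the same way, allowing only paths $x\ge\gamma$ and only paths $x\le\gamma$, respectively. Let $\mc Z(s)$ be the set of traps with $D>s$.

\begin{proposition}\label{p:flow}
Fix an interval and two ends. Almost surely:
\begin{itemize}
\item[(a)] $\mc Z(s)$ is finite for all $s>0$, and traps are dense among the paths with these ends.
\item[(b)] Every trap satisfies $D=\min\{B^+,B^-\}$, and $B^+\ne B^-$ if $D<\infty$.
\item[(c)] If $B^+(\gamma)<B^-(\gamma)$, the set $\{\gamma'\in\mc Z(D(\gamma)):\gamma'\ge\gamma\}$ has a least element. If $B^-(\gamma)<B^+(\gamma)$, the set $\{\gamma'\in\mc Z(D(\gamma)):\gamma'\le\gamma\}$ has a greatest element.
\end{itemize}
\end{proposition}

Call the element in (c) the \emph{successor} of $\gamma$. Let $\Phi_s\gamma$ be the first trap of depth larger than $s$ in the sequence formed by $\gamma$ and its iterated successors. In other words, each trap is left when $s$ reaches its depth, on the side of the lower barrier.

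\smallskip\noindent{\bf Main results.} Convergence of paths is always uniform on compact sets.

\begin{theorem}\label{t:fin}
Fix a continuous function $f$ on a compact interval.
\begin{itemize}
\item[(a)] For each $s>0$, almost surely, $\Phi_s\gamma$ is the same trap for all traps $\gamma$ which have the ends of $f$ and are close enough to $f$. Denote it by $\Phi_sf$.
\item[(b)] Let $X^N$ be the string with frozen ends started from deterministic configurations $\eta^N$ such that $\hat\eta^N\to f$. If $t_N^1,\dots,t_N^k$ have exponents $s_1,\dots,s_k>0$, then
\[
\big(\LL_N,\hat X^N_{t^1_N},\dots,\hat X^N_{t^k_N}\big)\quad\text{converges in law to}\quad\big(\LL,\Phi_{s_1}f,\dots,\Phi_{s_k}f\big)\;.
\]
\end{itemize}
\end{theorem}

Let $\Gamma^L_s=\Phi_sf$ for the function $f=0$ on $[0,L]$.

\begin{theorem}\label{t:main}
For each $s>0$, as $L\to\infty$, $\Gamma^L_s$ converges in probability to a path $\Gamma_s$ on $[0,\infty)$, which is a function of $\LL$. If $t_N^1,\dots,t_N^k$ have exponents $s_1,\dots,s_k>0$, the half-infinite string started from the flat configuration satisfies
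\[
\big(\LL_N,\hat X_{t^1_N},\dots,\hat X_{t^k_N}\big)\quad\text{converges in law to}\quad\big(\LL,\Gamma_{s_1},\dots,\Gamma_{s_k}\big)\;.
\]
The family $(a^{-2}\Gamma_{as}(a^3r))_{s,r}$ has the law of $(\Gamma_s(r))_{s,r}$ for every $a>0$. Almost surely, $\Gamma_s$ is locally a geodesic and does not vanish identically on any interval. Finally, $\bb P[\Gamma_s\ne\Gamma_{s'}]>0$ if $s\ne s'$.
\end{theorem}

The limit does not depend on $\alpha$. The choice $N=(\sigma^{-1}\log t)^3$ gives the following statement.

\begin{corollary}\label{c:aging}
Rescale lengths by $(\sigma^{-1}\log t)^3$ and heights by $\varrho(\sigma^{-1}\log t)^2$, and let $t\to\infty$.
\begin{itemize}
\item[(a)] \emph{(Aging.)} If $\log t'/\log t\to\theta\in(0,\infty)$, then $(X_t,X_{t'})$ converges in law to $(\Gamma_1,\Gamma_\theta)$. The difference $X_{t'}-X_t$ vanishes in probability if and only if $\theta=1$.
\item[(b)] \emph{(Localization.)} If $X$ and $X'$ evolve independently in the same environment, then $X_t-X'_t$ vanishes in probability, while $X_t$ does not.
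\end{itemize}
\end{corollary}

The proofs apply without change to the heat-bath and Metropolis rates, which are also monotone and reversible, and the limit is the same.

\section{Free energy estimates}\label{s3}

Let $S_R$ be the strip of points with height at most $RN^{2/3}$ in absolute value, and let $\Lambda(R,\ell)=\log(RN/\ell)$. Consider points $w_0,\dots,w_n$ forming consecutive pairs of lengths $\ell_j$ and slopes in $[-\frac12,\frac12]$. Let $\delta_j$ be the height of $w_j$ above the chord of $(w_0,w_n)$. In the Taylor expansion of $\varphi$ the linear terms cancel, so that
\begin{equation}\label{tay}
c\sum_j\frac{(\delta_j-\delta_{j-1})^2}{\ell_j}\;\le\;\bar F(w_0,w_n)-\sum_j\bar F(w_{j-1},w_j)\;\le\;C\sum_j\frac{(\delta_j-\delta_{j-1})^2}{\ell_j}\;.
\end{equation}
The first lemma is a chaining argument in the spirit of \cite{BSSly}.

\begin{lemma}\label{l:good}
There is a constant $A$ such that, for $K\ge400$, the following event $\mc G_N(K)$ satisfies $\limsup_N\bb P[\mc G_N(K)^c]\le C/K$.
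\begin{itemize}
\item[(i)] $|\log W|\le A\log N$ at all points with coordinates bounded by $100N$.
\item[(ii)] For all $R\ge K$ and all pairs in $S_R$ with coordinates bounded by $10N$, length $\ell\ge N^{1/12}$ and slope in $[-\frac13,\frac13]$, we have $|F-\bar F|\le A\Lambda(R,\ell)\ell^{1/3}$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is a union bound. Choose $j_0$ with $2^{j_0}\asymp N^{1/40}$. For $2^{j_0}\le2^j\le2N$, let $\bb L_j=2^j\bb Z\times2\lceil2^{2j/3}\rceil\bb Z$. A \emph{$j$-pair} is a pair in $\bb L_j\cup\bb L_{j+1}$ with length in $[2^j,2^{j+7}]$, slope in $[-\frac12,\frac12]$ and coordinates bounded by $50N$. There are at most $C(RN/2^j)^3$ of them in $S_R$. By (P1), each one satisfies $|F-\bar F|\le C\Lambda(R,2^j)2^{j/3}$, except with probability $C(RN/2^j)^{-4}$. Summing over $j$ and over $R=K,2K,4K,\dots$, we may assume that all these bounds hold.

We prove the lower bound in (ii), allowing slopes up to $2/5$ and coordinates up to $40N$. Let $2^{n+4}\le\ell<2^{n+5}$. For $j_0\le j\le n$, choose $u_j\in\bb L_j$ nearest to the chord, at a horizontal distance from $u$ in $[2^{j+1},3\cdot2^j)$. Choose $v_j$ symmetrically. In the sequence $u,u_{j_0},\dots,u_n,v_n,\dots,v_{j_0},v$, all consecutive pairs are $j$-pairs, at most two for each $j$, except the first and the last. For these two, $|F|+|\bar F|\le CN^{1/40}\log N\le\ell^{1/3}$ by (i). Superadditivity of $F$ and \eqref{tay} give
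\[
F(u,v)\;\ge\;\bar F(u,v)-C\sum_{j\le n}\Lambda(2R,2^j)2^{j/3}-2\ell^{1/3}\;\ge\;\bar F(u,v)-C\Lambda(R,\ell)\ell^{1/3}\;.
\]

For the upper bound, choose $u^-,v^+\in\bb L_n$ nearest to the extended chord, at a horizontal distance in $[\ell,\ell+2^n)$ before $u$ and after $v$. They form an $n$-pair in $S_{4R}$. Apply the lower bound and \eqref{tay} to $F(u,v)\le F(u^-,v^+)-F(u^-,u)-F(v,v^+)$.
\end{proof}

\begin{lemma}\label{l:conf}
There is $A_1$ such that the following holds on $\mc G_N(K)$, with $\omega(R,\ell)=A_1\Lambda(R,\ell)^{1/2}\ell^{2/3}$. Let $R\ge K$. Consider a pair in $S_R\cap([0,N]\times[-5N,5N])$ with length $\ell\ge N^{1/11}$, slope at most $1/100$ in absolute value and chord $\xi$. For $z\ge\omega(R,\ell)$,
\[
\mu_{u,v}\big[\max_i|\eta_i-\xi(i)|>z\big]\;\le\;N^2e^{-cz^2/\ell}\;\le\;N^{-10}\;.
\]
\end{lemma}

\begin{proof}
Extend the chord by $4\ell$ on both sides, to lattice points $u^-$ and $v^+$. Let $w$ be a point which the polymer can visit, at a vertical distance $z'>z$ from the chord. The pairs $(u^-,w)$ and $(w,v^+)$ have slopes in $[-\frac13,\frac13]$, and the probability of visiting $w$ is
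\[
\frac{Z(u,w)Z(w,v)}{Z(u,v)}\;\le\;\frac{Z(u^-,w)\,Z(w,v^+)}{Z(u^-,u)\,Z(u,v)\,Z(v,v^+)}\;.
\]
Put $\zeta=z'/\ell^{2/3}$. By (ii) and \eqref{tay}, the logarithm of the right-hand side is at most
\[
-\ell^{1/3}\{c\zeta^2-C\Lambda(R,\ell)-C\log(10+\zeta)\}\;.
\]
For $A_1$ large the first term dominates. It remains to sum over $w$.
\end{proof}

\noindent{\bf Convention.} From now on we fix a sequence $N\to\infty$. By (P2), we realize the environments on one space, in such a way that $\LL_N\to\LL$ almost surely. A limit holds \emph{in good environments} if, for each $K$, it holds a.s.\ along those $N$ for which $\mc G_N(K)$ occurs. By Lemma \ref{l:good}, it then holds in probability. Moreover, almost surely some $K$ has infinitely many such $N$. We write the arguments for the interval $[0,1]$. Other intervals are reduced to it by a translation and a change of $N$.

Consider a string whose rescaled ends converge. For a set $\mc A$ of paths, let $Z_N(\mc A)$ be $e^{-N\varphi(0)}$ times the total weight of $\{\eta:\hat\eta\in\mc A\}$.

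\begin{lemma}\label{l:ldp}
In good environments, for all ends, all open sets $\mc O$ and all closed bounded sets $\mc F$,
\[
\liminf_N a_N^{-1}\log Z_N(\mc O)\ge\sup_{\mc O}|x|\;,\qquad\limsup_N a_N^{-1}\log Z_N(\mc F)\le\sup_{\mc F}|x|\;,
\]
where the suprema run over paths with the limiting ends.
\end{lemma}

\begin{proof}
Fix $\epsilon>0$ and a large $m$. Uniformly on bounded sets, a lattice skeleton has weight $\exp\{N\varphi(0)+a_N(H_m+o(1))\}$, and there are at most $N^m$ skeletons. Given the skeleton, by Lemma \ref{l:conf}, $\hat\eta$ is within $\epsilon$ of the linear interpolation, except with probability $\exp\{-c\epsilon^2ma_N\}$.

Since $H_m\ge|x|$ at the skeleton of $x$, this gives the lower bound. In the upper bound, the exceptional configurations contribute at most $C-c\epsilon^2m$. The others have a skeleton whose geodesic interpolation is within $2\epsilon$ of $\mc F$. Let $m\to\infty$ and then $\epsilon\to0$, using the compactness of $\{|x|\ge a\}$.
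\end{proof}

\section{Relaxation at small scales}\label{s4}

In this section we work on $\mc G_N(K)$, with $N$ large. We use the heat-bath dynamics, which resamples each particle at rate one. Its Dirichlet form is $\mc E(f)=\sum_i\mu(\Var_if)$, where $\mu=\mu_{u,v}$, and its eigenvalues are $0=\lambda_0<\lambda_1\le\cdots$. Let $T(u,v)=\max\{1,1/\lambda_1\}$. By (i), the Dirichlet form of \eqref{gen} is within a factor $N^{C}$ of $\mc E$, and all configurations have mass at least $e^{-C\ell\log N}$. In particular,
\begin{equation}\label{triv}
\log T(u,v)\;\le\;C\ell\log N\;.
\end{equation}
We improve this bound by an induction on the length. Recursive bounds on barriers appear in \cite{MDK}, and the comparison with shrinking caps in Lemma \ref{l:desc} is adapted from \cite{CMT}.

For a pair over $[i,i+\ell]$, the mesh $m$ consists of the points $i_k=i+\lfloor k\ell/m\rfloor$. The \emph{cells} are the intervals $(i_{k-1},i_k)$ and the \emph{blocks} are the intervals $(i_{k-1},i_{k+1})$. We write $\mu(x)$ for the mass of a skeleton $x$.

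\begin{lemma}\label{l:poin}
Let $G\subset G'$ be sets of skeletons of positive mass, let $z^1,\dots,z^n\in G'$, and let $\tau,\Theta\ge1$, $d\ge0$. Assume that:
\begin{itemize}
\item[(a)] from any configuration, the skeleton at time $\tau$ is in $G$ with probability at least $1/2$;
\item[(b)] $T\le\Theta$ for all blocks of all skeletons in $G'$;
\item[(c)] each $x\in G$ can be transformed into some $z^j$ by changing one coordinate at a time, through skeletons of $G'$ of mass at least $e^{-d}\mu(x)$.
\end{itemize}
Then $1/\lambda_n\le N^{3m}\,\tau\,\Theta\,e^d$.
\end{lemma}

\begin{proof}
By (a), the process killed on $G$ has smallest eigenvalue at least $1/(2\tau)$. Since $\mc E(h)\le N\mu(h^2)$ for all $h$,
\[
\mu(f^2\mathbf 1_{G^c})\;\le\;2\tau\,\mc E(f\mathbf 1_{G^c})\;\le\;4\tau\,\mc E(f)+4\tau N\mu(f^2\mathbf 1_G)\;.
\]
Let $\bar f(x)$ be the mean of $f$ given the skeleton $x$, and assume that $\bar f(z^j)=0$ for all $j$. Given $x$, the cells are independent, and each of them lies in a block. By (b), $\mu(x)\Var(f\,|\,x)\le m\Theta\,\mc E(f)$.

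If $y,y'\in G'$ differ in one coordinate, they induce the same law outside the corresponding block. Bounding the variance in this block from below, we get
\[
\min\{\mu(y),\mu(y')\}\,[\bar f(y)-\bar f(y')]^2\;\le\;2\Theta\,\mc E(f)\;.
\]
There are at most $N^{m-1}$ skeletons, so the sequences in (c) may be taken no longer than that. Hence $\mu(x)\bar f(x)^2\le2N^{2m-2}\Theta e^d\mc E(f)$ for $x\in G$. Summing over $G$ gives $\mu(f^2)\le N^{3m}\tau\Theta e^d\mc E(f)$. This holds on a subspace of codimension at most $n$, and the min-max principle concludes the proof.
\end{proof}

A pair over a subinterval of $[0,N]$ is \emph{admissible} if its heights are bounded by $5N-4\ell$ and its slope by $N^{-1/40}(1+\log_2(N/\ell))$. Another pair over a subinterval of $[0,N]$ is then admissible if it is at most half as long, its heights exceed the previous ones by at most $2\ell$, and its slope differs by at most $N^{-1/40}$.

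\begin{proposition}\label{p:T}
There is $B$ such that, for $K$ large, for all $R\ge K$ and all admissible pairs in $S_R$,
\begin{equation}\label{Tb}
\log T(u,v)\;\le\;B\,(\log R)\,N^{1/12}\ell^{1/4}\;.
\end{equation}
\end{proposition}

The induction step relies on the next lemma, in which $M_0$ is a large constant independent of $B$.

\begin{lemma}\label{l:desc}
Fix $M\ge M_0$ and let $\max\{K,M^3\}\le R\le N$. Consider an admissible pair in $S_R$ with length $\ell\ge N^{1/10}$ and chord $\xi$. Assume \eqref{Tb} for all admissible pairs of length at most $\ell/2$ and all strips. Set
\[
\Theta=\exp\{2B(\log R)N^{1/12}(3\ell/M)^{1/4}\}\;,\qquad\kappa_1=16M^2\omega(R^2,\ell)\;.
\]
Then $\kappa_1\le RN^{2/3}/2$, and condition {\rm(a)} of Lemma \ref{l:poin} holds at mesh $M$, with $\tau=N^4\Theta$ and $G=\{x:|x_k-\xi(i_k)|\le\kappa_1/4\text{ for all }k\}$.
\end{lemma}

\begin{proof}
For $j\ge0$ let $R_j=R^{2^j}$, and for $j\ge1$ let
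\[
m_j=16^{j-1}M\;,\qquad\kappa_j=16m_j^2\,\omega(R_j,\ell)\;.
\]
Let $J\ge1$ be the first index with $R_JN^{2/3}\ge4\ell$. Put $h_J=\ell$, and $h_j=\lfloor R_jN^{2/3}/4\rfloor$ for $j<J$. Since $R_J\le N^2$, for $j\le J$ we have $m_j\le M\log^4N$ and $\kappa_j\le\ell^{2/3}\log^9N$. Since $\omega$ increases with $\ell$ and $M\le R^{1/3}$, for $M_0$ large we also have
\begin{equation}\label{kap}
\kappa_j\;\le\;16\cdot256^{j-1}R^{2/3}A_1(2^j\log R)^{1/2}N^{2/3}\;\le\;R_{j-1}N^{2/3}/2\;.
\end{equation}

By symmetry and monotonicity it suffices to bound from above the process started from the maximal configuration. By the censoring inequality \cite[Theorem 1.1]{PW}, this process becomes stochastically higher if we suppress updates according to a deterministic schedule. Our schedule consists of the stages $j=J,\dots,1$.

Stage $j$ uses the mesh $m_j$. Let $\psi$ be the parabola which vanishes at the two ends and has second derivative $-2/\ell^2$, and consider the caps
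\[
\xi+h+\kappa_j\psi\;,\qquad0\le h\le h_j\;.
\]
Suppose that the skeleton lies below the cap $h\ge1$. Update the blocks one after the other, each for a time $N^2\Theta$.

While a block is updated, it lies below the string whose ends are the lattice points just above the cap, started from its own maximal configuration. These ends form an admissible pair in $S_{R_j}$, of length between $\ell/m_j$ and $3\ell/m_j$. By the assumption and the choice of $m_j$, it satisfies $T\le\Theta$. The auxiliary string is thus within $N^{-10}$ of equilibrium at the end of the update.

At the middle point of the block, the chord of the cap is lower than the cap by at least $\kappa_j/(4m_j^2)=4\omega(R_j,\ell)$. By Lemma \ref{l:conf}, this point ends below the cap $h-1$, except with probability $2N^{-10}$. Therefore $h_j$ sweeps bring the skeleton below the cap $h=0$, and hence below $\xi+\kappa_j/4$.

For $j\ge2$, \eqref{kap} gives $\kappa_j/4\le h_{j-1}$. As the mesh $m_{j-1}$ is contained in the mesh $m_j$, the next stage can begin. The first stage can begin because $h_J=\ell$. The whole schedule has at most $N^2$ block updates, so it fits in the time $N^4\Theta$ and fails with probability at most $2N^{-8}$.
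\end{proof}

\begin{proof}[Proof of Proposition \ref{p:T}]
We may assume that $R\le N$ and $K\ge M_0^3$. For $\ell\le N^{1/10}$, \eqref{Tb} follows from \eqref{triv}. For larger $\ell$, apply Lemma \ref{l:desc} with $M=M_0$, and Lemma \ref{l:poin} with $G'=G$, $n=1$ and any $z^1\in G$.

The blocks of $G$ are admissible pairs in $S_{R^2}$, so (b) holds with the same $\Theta$. The set $G$ is a product. By (ii) and \eqref{tay}, condition (c) therefore holds with
\[
d\;\le\;C(M_0)\,\Lambda(R,\ell)\ell^{1/3}\;\le\;12\,C(M_0)(\log R)N^{1/12}\ell^{1/4}\;.
\]
It follows that $\log T\le\{4(3/M_0)^{1/4}B+C'(M_0)\}(\log R)N^{1/12}\ell^{1/4}$. Take $M_0\ge3\cdot8^4$ and $B\ge2C'(M_0)$.
\end{proof}

We now return to a string over $[0,N]$ whose rescaled ends converge, and to the dynamics \eqref{gen}. Let $Q_m=[-m^4,m^4]^{m-1}$.

\begin{corollary}\label{c:spec}
There is a deterministic sequence $\delta_m\to0$ with the following property. Fix $d>0$, and let $m$ be large in terms of $d$, $K$, $\LL$ and the ends. Assume that every $x\in Q_m$ is joined to one of the points $z^1,\dots,z^n$ by a continuous curve in $\{H_m\ge H_m(x)-d\}$. Then, in good environments, $\limsup_Na_N^{-1}\log(1/\lambda_n)\le d+\delta_m$.
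\end{corollary}

\begin{proof}
It is enough to consider the heat-bath dynamics. Apply Lemma \ref{l:desc} with $M=m$ and $R=m^3$. After rescaling, $G$ is contained in $Q_m$. By (L3), $H_m\ge-5m^{10}$ on $Q_m$, so the coordinates along all the curves are bounded by $Cm^5$.

Let $G'$ be the set of skeletons in $S_{m^6}$. By Proposition \ref{p:T}, its blocks satisfy $T\le\Theta$. Round the curves to the lattice. Since $\LL_N\to\LL$ uniformly on compact sets, condition (c) of Lemma \ref{l:poin} holds with $(d+o(1))a_N$ in place of $d$. Finally, $\log\Theta\le Cm^{-1/4}(\log m)\,a_N$.
\end{proof}

\section{Traps of the landscape}\label{s5}

We fix the interval $[0,1]$ and two ends. An \emph{$m$-box} is the set of paths whose $m$-skeleton lies in a product of compact intervals. It is closed under $\vee$ and $\wedge$. By the compactness of $\{|x|\ge a\}$, for every large $m$ a trap is the unique maximizer of the length in some rational $m$-box, and its skeleton is interior to this box. In particular, traps are concatenations of geodesics.

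The next lemma is a form of the statistical tilt symmetry of \cite{SVBO}.

\begin{lemma}\label{l:tilt}
Let $S$ be a linear function of the $m$-skeleton. Consider a property of the functional $|\cdot|$ which is not affected by adding a constant, nor by translating all paths by a piecewise linear function with nodes $k/m$. Suppose that, almost surely, $|\cdot|+hS$ has this property for only countably many $h$. Then almost surely $|\cdot|$ does not have it.
\end{lemma}

\begin{proof}
Let $c$ be such a piecewise linear function, vanishing at $0$ and $1$, with slopes $c'_k$. By (L1) and (L2), applied to each cell, the functional $x\mapsto|x-c|$ has the law of
\[
x\;\mapsto\;|x|+2\sum_k(c_k'-c'_{k+1})\,x(k/m)+\text{const}\;.
\]
For each $h$ we can choose $c$ so that the sum equals $hS$. The probability of the property is thus independent of $h$, and it vanishes by Fubini's theorem.
\end{proof}

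\begin{lemma}\label{l:dense}
Almost surely, distinct local maxima of the length have distinct lengths. Consequently, all local maxima are traps. Moreover, traps are dense.
\end{lemma}

\begin{proof}
Two distinct local maxima maximize the length in two rational $m$-boxes whose $k$-th intervals are disjoint, for some $m$ and $k$. Take $S(x)=x(k/m)$. The difference between the maxima of $|\cdot|+hS$ in the two boxes is strictly monotone in $h$. The first claim follows from Lemma \ref{l:tilt}.

Maximize $H_m$ in a rational box over all coordinates but one. The result is a sum of two independent processes, each of the form given in (L4). Its maximum is a.s.\ not attained at an end of the remaining interval. Hence the maximizer of $H_m$ is interior to the box, and its interpolation is a trap. Given a path, take $m$ large and a small box around its skeleton.
\end{proof}

The next lemma bounds the barriers hidden below a given mesh. We state it for a general interval $J$, divided into $m$ equal cells.

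\begin{lemma}\label{l:link}
For each $R$ there is an a.s.\ finite $C$ with the following property. Let $J\subset[-R,R]$ have length $\ell$. Let $x,x'$ be paths on $J$ with the same ends, bounded by $R$, and with lengths at least $a$. Assume that $H_m\ge a$ on the segment which joins their $m$-skeletons. Then $x$ is linked to $x'$ through paths of length at least $a-C(\ell/m)^{1/4}$ whose $m$-skeletons lie on this segment.
\end{lemma}

\begin{proof}
For $M=m,2m,\dots$ we construct a continuous curve from the $M$-skeleton of $x$ to that of $x'$, which projects onto the segment and along which $H_M\ge a_M$. For $M=m$ we take the segment and $a_m=a$.

Given the old coordinates, $H_{2M}$ is a sum of functions of one new coordinate each, and their maxima add up to $H_M$. By (L3), each of these functions is within $C(\ell/M)^{1/4}$ of a concave one on bounded sets. So if we move the new coordinates straight to their maximizers, one at a time, $H_{2M}$ never drops more than $2C(\ell/M)^{1/4}$ below its initial value.

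Do this at the skeleton of $x$. Then follow the previous curve for a short time with the new coordinates frozen, optimize them again, and so on. At the end, reverse the procedure to reach the skeleton of $x'$. By uniform continuity this gives $a_{2M}=a_M-C'(\ell/M)^{1/4}$. By (L3), each maximizer is within $C(\ell/M)^{1/2}$, up to a logarithm of the height, of the mean of its neighbors. All the curves therefore stay in a fixed bounded set.

The interpolations of points of these curves have length at least $a-C(\ell/m)^{1/4}$, so they are equicontinuous. For $M$ large, closely spaced points give an $\epsilon$-chain from $x$ to $x'$.
\end{proof}

The last lemma of this section uses the BK inequality, as is done for disjoint geodesics in \cite{BHS}.

\begin{lemma}\label{l:bk}
Almost surely, for every rational interval $J$ and every $a$, there is no infinite sequence of pairwise disjoint paths on $J$ which have length larger than $-a$ and whose ends converge.
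\end{lemma}

\begin{proof}
Fix $J=[r,r']$ and an integer $a$. By (L1) and continuity, $\bb R^2$ is covered by countably many open rectangles $I$ such that
\[
\pi\;=\;\bb P\Big[\sup_{(p,q)\in \bar I}\LL(p,r;q,r')<-a-1\Big]\;>\;0\;.
\]
Fix one of them. Let $\mc A_N$ be the event that $\LL_N(p,r;q,r')>-a-1$ for some lattice points with $(p,q)\in I$. It is increasing in the weights, and $\limsup_N\bb P[\mc A_N]\le1-\pi$.

Suppose that there are $k$ disjoint paths with ends in $I$ and lengths larger than $-a$. Surround them by disjoint tubes. By the lower bound of Lemma \ref{l:ldp}, for all large $N$ such that $\mc G_N(K)$ occurs, the weights in each single tube force $\mc A_N$. By the BK inequality \cite{BK}, in its version for general product measures \cite{AGH}, such paths exist with probability at most $(1-\pi)^k+C/K$. Let $k,K\to\infty$.
\end{proof}

\section{One-sided barriers}\label{s6}

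For a trap $\gamma$ write $E(x)=|\gamma|-|x|$ and $\mc Y=\mc Y_\gamma$. By \eqref{mod},
\begin{equation}\label{sub}
E(x\vee y)+E(x\wedge y)\;\le\;E(x)+E(y)\;.
\end{equation}

\begin{lemma}\label{l:min}
Every trap satisfies $D=\min\{B^+,B^-\}$.
\end{lemma}

\begin{proof}
Clearly $D\le B^\pm$. Let $(x_i)$ be an $\epsilon$-chain from $\gamma$ to $\mc Y$ with $E\le d$. Consider the chains $x_i\vee\gamma$ and $x_i\wedge\gamma$. By \eqref{sub}, the last element of one of them belongs to $\mc Y$. Stop at the first index at which one of the two is in $\mc Y$. Before this index both have $E\ge0$, and hence $E\le d$ by \eqref{sub}. We obtain a one-sided $\epsilon$-chain to $\mc Y$ with $E\le d$.
\end{proof}

The next proposition is the central step. It states that the upper barrier can be crossed in such a way that the most expensive paths stay away from the trap.

\begin{proposition}\label{p:far}
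Almost surely, the following holds for every trap $\gamma$ with $d=B^+(\gamma)<\infty$. There are $c,\zeta>0$ such that, for all small $\epsilon$, some $\epsilon$-chain in $\{x\ge\gamma,\ E(x)\le d+\epsilon\}$ leads from $\gamma$ to $\mc Y$ and has all its elements in
\[
\{E(x)\le d-c\}\;\cup\;\{\|x-\gamma\|\ge\zeta\}\;.
\]
\end{proposition}

\begin{proof}
Fix an $m$-box $\mc U$ in which $\gamma$ is the unique maximizer, with interior skeleton. Then $E\ge0$ on $\mc U$, and $\mc U\cap\mc Y=\varnothing$. For $x\le y$, we write $[x,y]$ for the set of paths between $x$ and $y$.

\smallskip\noindent{\bf Step 1: paths close to $\gamma$.} For each $\delta>0$ there is $a(\delta)>0$ such that $\mc U$ contains the ball of radius $a(\delta)$ around $\gamma$ and the following holds.
\begin{equation}\label{near}
\begin{gathered}
\text{If $\gamma\le x\le\gamma+a(\delta)$ and $E(x)\le2d$, then}\\
\text{$\gamma$ is linked to $x$ inside $\{x'\ge\gamma,\ E(x')\le E(x)+\delta\}$.}
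\end{gathered}
\end{equation}
Indeed, take a multiple $m'$ of $m$ for which the error in Lemma \ref{l:link} is at most $\delta/2$. Take $a(\delta)$ so small that $H_{m'}\ge|\gamma|-\delta/2$ within distance $a(\delta)$ of the skeleton of $\gamma$. The lemma gives chains in $\mc U$ with $E\le E(x)+\delta$. Replace each element $x'$ by $x'\vee\gamma$. This does not increase $E$, because $x'\wedge\gamma\in\mc U$. We set $a_0=a(d/10)$.

\smallskip\noindent{\bf Step 2: an increasing chain.} Choose an integer which bounds all paths with $E\le2d$. Let $\bar\gamma$ be the interpolation of the $m$-skeleton whose coordinates all equal this integer. Its geodesics are unique. If $E(x)\le2d$, then $x\vee\bar\gamma$ has the same skeleton as $\bar\gamma$. By \eqref{sub}, $E(x\wedge\bar\gamma)<E(x)$ unless $x\le\bar\gamma$. In particular $\gamma\le\bar\gamma$.

We claim that for each $\epsilon\le d$ there is an $\epsilon$-chain
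\begin{equation}\label{chain}
\gamma=x_0\le x_1\le\dots\le x_n\le\bar\gamma\;,\qquad x_n\in\mc Y\;,\qquad E(x_i)\le d+\epsilon\;.
\end{equation}
The argument is that of \cite{BS} for graph searching. Consider the sequences with $x_0=\gamma$, $x_n\in\mc Y$, $\gamma\le x_i\le x_{i-1}+\epsilon$ and $E(x_i)\le d+\epsilon$. For some $n$ they form a non-empty compact set. Minimize $\sum_iE(x_i)$ and, among the minimizers, minimize $\sum_i\int x_i$.

Since all terms can be replaced by $x_i\wedge\bar\gamma$, we have $x_i\le\bar\gamma$. Suppose that $x_{i-1}\not\le x_i$ for some $i$. If $E(x_{i-1}\wedge x_i)\le E(x_{i-1})$, replace $x_{i-1}$ by $x_{i-1}\wedge x_i$. Otherwise $E(x_{i-1}\vee x_i)<E(x_i)$ by \eqref{sub}, and we replace $x_i$ by $x_{i-1}\vee x_i$. In both cases the constraints are preserved, which contradicts minimality.

\smallskip\noindent{\bf Step 3: covers and contact points.} We claim that there are $\ell_0>0$ and $b\in(0,a_0)$ with the following two properties.
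\begin{itemize}
\item[(C1)] For each interval $J$ of length at most $\ell_0$, there is a path $g_J$ with $\|g_J-\gamma\|\le a_0$ and $E(g_J)\le d/4$, such that $g_J\ge\bar\gamma\wedge(\gamma+b)$ on $J$.
\item[(C2)] Each path $x$ with $\gamma\le x\le\gamma+b$ and $E(x)\le2d$ coincides with $\gamma$ at some points $0=r_0<\dots<r_N=1$ with $r_j-r_{j-1}\le\ell_0$.
\end{itemize}
By compactness, it suffices to prove (C1) in a neighborhood of each point $r$. If $0<r<1$, add the node $r$ to the skeleton of $\gamma$, raise it slightly, and interpolate by geodesics. If $r=0$, follow $\bar\gamma$ up to a small abscissa, then a geodesic to $\gamma(1/m)$, and then $\gamma$. The case $r=1$ is symmetric. As the perturbation vanishes, the continuity of $\LL$ gives $\limsup E\le0$. Every limit point of these paths has the skeleton of $\gamma$ and $E\le0$, so it equals $\gamma$. This proves (C1).

Now cut $[0,1]$ into rational intervals of length at most $\ell_0/2$. If (C2) failed for every $b$, there would be paths with $E\le2d$ which converge to $\gamma$ and lie strictly above $\gamma$ on one of these closed intervals. A subsequence is pairwise disjoint on that interval, and by (L3) the lengths on it are bounded below. This contradicts Lemma \ref{l:bk}. Decreasing $b$ preserves (C1), so the claim is proved.

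\smallskip\noindent{\bf Step 4: a dip above the chain.} By Lemma \ref{l:dense}, applied to slightly raised rational ends, there is a trap $g$ with $\gamma+b/8\le g\le\gamma+b/2$. There are $\rho\le b/2$ and $\beta\in(0,d)$ such that every path with the ends of $g$, at a distance between $\rho/2$ and $\rho$ from $g$, has length at most $|g|-\beta$. Set
\[
\zeta=\min\{b/16,\ a(\beta/8)/2\}\;,\qquad c=\min\{d/10,\ \beta/4\}\;,
\]
and let $\epsilon\le\min\{\zeta,\rho/2,\beta/8\}$.

In the chain \eqref{chain}, let $f=x_{i_0}$ be the first element with $\|f-\gamma\|\ge\zeta$. Then $f\le\gamma+2\zeta\le g$. Since $x_n\notin\mc U$, there is a first index $i_1$ with $\|x_{i_1}\vee g-g\|\ge\rho/2$. It satisfies $i_1>i_0$ and $|x_{i_1}\vee g|\le|g|-\beta$. By \eqref{mod}, $E(x_{i_1}\wedge g)\le d+\epsilon-\beta$. Let $w$ minimize $E$ on $[f,x_{i_1}\wedge g]$. Then
\begin{equation}\label{dip}
f\;\le\;w\;\le\;\bar\gamma\wedge(\gamma+b)\;,\qquad E(w)\;\le\;d+\epsilon-\beta\;.
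\end{equation}

Call a path $u\ge f$ a \emph{shortcut} if it minimizes $E$ on $[f,u]$. For $i\ge i_0$ we have $x_i\wedge u\in[f,u]$, so that $E(x_i\vee u)\le E(x_i)$ by \eqref{sub}. Thus $(x_i\vee u:i\ge i_0)$ is an $\epsilon$-chain from $u$ to $\mc Y$ with $E\le d+\epsilon$. It stays above $f$, hence at distance at least $\zeta$ from $\gamma$. It remains to link $\gamma$ to some shortcut inside $\{x\ge\gamma,\ E\le d-c\}$.

\smallskip\noindent{\bf Step 5: reaching a shortcut.} Apply (C2) to $w$. Let $e_j$ be the length of $\gamma$ minus the length of $w$ on $[r_{j-1},r_j]$. Since $E\ge0$ on $\mc U$, we have $e_j\ge0$. Moreover $\sum_je_j=E(w)\le d$.

Suppose first that $e_j>d/2$ for some $j$, and let $J=[r_{j-1},r_j]$. The path $w\wedge g_J$ belongs to $\mc U$ and equals $w$ on $J$. Outside $J$ its length is at most that of $\gamma$, so $E(w\wedge g_J)\ge e_j$. By \eqref{sub}, $E(w\vee g_J)\le3d/4$. A minimizer of $E$ on $[f,w\vee g_J]$ is a shortcut, and it lies below $\gamma+a_0$. By \eqref{near}, it is linked to $\gamma$ with $E\le3d/4+d/10\le d-c$.

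Suppose now that $e_j\le d/2$ for all $j$. Then some contact point $r$ splits the sum $\sum_je_j$ into two parts, both at most $3d/4$. At this point $f(r)=w(r)=\gamma(r)$. Write $(x,y)$ for the path equal to $x$ on $[0,r]$ and to $y$ on $[r,1]$. By \eqref{dip},
\[
E((w,f))+E((f,w))\;=\;E(w)+E(f)\;\le\;2d+2\epsilon-\beta\;.
\]
By symmetry we may assume that $u=(w,f)$ satisfies $E(u)\le d+\epsilon-\beta/2$. It is a shortcut. Indeed, if $x\in[f,u]$ then $(x,w)\in[f,w]$, and therefore $E(x)-E(u)=E((x,w))-E(w)\ge0$.

We build the two parts of $u$ one after the other. By \eqref{near}, $\gamma$ is linked to $(w,\gamma)$ with $E\le3d/4+d/10$. Again by \eqref{near}, $\gamma$ is linked to $(\gamma,f)$ with $E\le E((\gamma,f))+\beta/8$. Replace each element $x'$ of the latter chains by $x'\vee(w,\gamma)$. Since $x'\wedge(w,\gamma)\in\mc U$, \eqref{sub} shows that this links $(w,\gamma)$ to $u$ with
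\[
E\;\le\;E(u)+\beta/8\;\le\;d-\beta/4\;\le\;d-c\;.\qedhere
\]
\end{proof}

\begin{proposition}\label{p:ties}
Almost surely, no trap satisfies $B^+=B^-<\infty$. For each fixed $s$, almost surely no trap has depth $s$.
\end{proposition}

\begin{proof}
Let $S(x)=\sum_{0<k<m}x(k/m)$. The paths in Proposition \ref{p:far} are equicontinuous. For all large $m$, the condition $\|x-\gamma\|\ge\zeta$ may therefore be replaced by $S(x-\gamma)\ge\zeta/2$. In this case we say that $\gamma$ is \emph{$m$-regular}.

All these notions make sense for the functional $|\cdot|_h=|\cdot|+hS$, which also satisfies \eqref{mod}. Fix $m$ and a rational $m$-box $\mc U$. Let $P$ be the set of $h$ for which $|\cdot|_h$ has a unique maximizer in $\mc U$, and this maximizer has an interior skeleton, is $m$-regular and satisfies $B^+=B^-<\infty$. By Lemma \ref{l:tilt}, it is enough to prove that $P$ is countable. We show that each $h\in P$ is isolated on the right.

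Let $h<h'$ be points of $P$, with maximizers $\gamma,\gamma'$ and functions $E,E'$. By \eqref{mod} and uniqueness, $\gamma\le\gamma'$. By compactness, $\gamma'\to\gamma$ as $h'\to h$. If $x\ge\gamma$, then $x\wedge\gamma'\in\mc U$, and \eqref{mod} gives
\begin{equation}\label{gain}
E'(x\vee\gamma')\;\le\;|x\wedge\gamma'|_{h'}-|x|_{h'}\;\le\;E(x)-(h'-h)\,S\big((x-\gamma')^+\big)\;.
\end{equation}
The map $x\mapsto x\vee\gamma'$ sends the chains of Proposition \ref{p:far} to chains from $\gamma'$ to $\mc Y_{\gamma'}$, because their last elements lie outside $\mc U$. For $h'$ close to $h$ we have $S(\gamma'-\gamma)\le\zeta/4$, and so
\[
B^+(\gamma')\;\le\;B^+(\gamma)-\min\{c,\ (h'-h)\zeta/4\}\;.
\]
The mirror image of \eqref{gain} gives $E(x\wedge\gamma)\le E'(x)$ for $x\le\gamma'$. Hence $B^-(\gamma')\ge B^-(\gamma)=B^+(\gamma)>B^+(\gamma')$, which contradicts $h'\in P$.

The same argument shows that a.s.\ no trap has $B^+=s$. By reflection, no trap has $B^-=s$. The second claim now follows from Lemma \ref{l:min}.
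\end{proof}

Lemma \ref{l:min} and Proposition \ref{p:ties} prove Proposition \ref{p:flow}(b).

\section{Scaling limit of finite strings}\label{s7}

In this section the limits are taken in good environments, and probabilities refer to the dynamics in a fixed environment. We denote by $P_t$ the semigroup of \eqref{gen} and by $\mu$ its reversible measure. For a trap $\gamma$, take $\rho>0$ so small that $\gamma$ is the unique maximizer within distance $\rho$, and set
\[
\nu_\gamma\;=\;\mu\big(\,\cdot\,\big|\ \|\hat\eta-\gamma\|\le\rho\big)\;.
\]
By Lemma \ref{l:ldp}, $\nu_\gamma$ is concentrated on any neighborhood of $\gamma$. It changes by $o(1)$ in total variation when $\rho$ is decreased.

If $\gamma\le\gamma'$, the two balls are ordered intervals of a distributive lattice, and the weights are multiplicative. By Holley's inequality \cite{Hol}, $\nu_\gamma$ is then stochastically dominated by $\nu_{\gamma'}$.

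\begin{lemma}\label{l:meta}
Start the string from $\nu_\gamma$, and let $t_N$ have exponent $s$.
\begin{itemize}
\item[(a)] For each $\epsilon>0$ there is $c=c(\gamma,\epsilon,\LL)>0$ such that, with probability tending to one, $\|\hat X_t-\gamma\|\le\epsilon$ for all $t\le e^{ca_N}$.
\item[(b)] If $D(\gamma)>s$, then $\nu_\gamma P_{t_N}-\nu_\gamma\to0$ in total variation.
\item[(c)] If $B^-(\gamma)>s$, then $\hat X_{t_N}\ge\gamma-\epsilon$ with probability tending to one, for every $\epsilon>0$. The symmetric statement holds for $B^+$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mc A$ be a bounded neighborhood of $\gamma$, on whose closure $\gamma$ is the unique maximizer. Assume that $E>d$ on a closed neighborhood of its boundary. By Lemma \ref{l:ldp}, $\mu(\cdot\,|\mc A)$ is within $o(1)$ of $\nu_\gamma$. This measure is stationary for the dynamics in which the jumps out of $\mc A$ are suppressed. Since the total rate is at most $N^C$, the same lemma bounds by $t\,e^{-da_N+o(a_N)}$ the probability of attempting such a jump before time $t$. A small ball gives (a).

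For (b), take $s<d<D(\gamma)$, and $\epsilon$ such that no $3\epsilon$-chain in $\{E\le d\}$ leads from $\gamma$ to $\mc Y_\gamma$. Let $\mc A$ be the $\epsilon$-neighborhood of the set of paths which such chains reach. It has the required properties.

For (c), suppress all jumps above the ceiling $\gamma+\rho$. The resulting string lies below the original one, and it is reversible for $\mu(\cdot\,|\,\hat\eta\le\gamma+\rho)$. If $x\le\gamma+\rho$, then $E(x\vee\gamma)\ge0$, and so $E(x\wedge\gamma)\le E(x)$. If moreover $x\in\mc Y_\gamma$, then $x\wedge\gamma\in\mc Y_\gamma$. Hence the barrier below the ceiling equals $B^-(\gamma)$. The proof of (b), carried out in the closed set $\{x\le\gamma+\rho\}$, shows that the lower string is close to $\gamma$ at time $t_N$.
\end{proof}

\begin{proposition}\label{p:mix}
Almost surely, $\mc Z(s)$ is finite for all $s>0$. Let $t_N$ have an exponent $s$ which is not the depth of a trap. Then, uniformly in the initial distribution, the law of $X_{t_N}$ is within $o(1)$ in total variation of a convex combination of the measures $\nu_\gamma$, $\gamma\in\mc Z(s)$.
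\end{proposition}

\begin{proof}
Fix $0<d<s$, and a large $m$ such that $d+\delta_m<s$. For $x\in Q_m$, consider the component of the bounded open set $\{H_m>H_m(x)-d\}$ which contains $x$. Let $z(x)$ maximize $H_m$ in it. The interpolation of $z(x)$ is a local maximum, and hence a trap.

This trap has depth at least $d$. Indeed, for $d'<d$ and $\epsilon$ small, the skeletons along an $\epsilon$-chain with $E\le d'$ remain in the component. If the chain ended in $\mc Y$, its last element would be a second local maximum with the same length, contrary to Lemma \ref{l:dense}.

The points $z(x)$ are bounded. By uniform continuity, two of them which are close enough lie in each other's components, and then they coincide. Thus there is a finite number $n$ of them.

By Corollary \ref{c:spec}, $\lambda_nt_N\ge e^{ca_N}$, while all configurations have mass at least $e^{-CN\log N}$. By the spectral decomposition, every law $\xi P_{t_N}$ is within $o(1)$ of the $n$-dimensional space $\mc V_N$ spanned by the first $n$ left eigenvectors.

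By Lemma \ref{l:meta}(b), this applies to the measures $\nu_\gamma$, for $\gamma$ in any finite subset of $\mc Z(s)$. For $\rho$ small these measures are mutually singular. Their approximations $\nu'_\gamma\in\mc V_N$ therefore satisfy
\[
\Big\|\sum_\gamma c_\gamma\nu'_\gamma\Big\|_{\ell^1}\;\ge\;(1-o(1))\sum_\gamma|c_\gamma|\;,
\]
and $|\mc Z(s)|\le n$. This proves the first claim.

If $s$ is not a depth, we can now choose $d$ so that no depth lies in $[d,s]$. The $n$ traps above then belong to $\mc Z(s)$, so the $\nu'_\gamma$ form a basis of $\mc V_N$. It follows that $\xi P_{t_N}=\sum_\gamma c_\gamma\nu_\gamma+o(1)$, with bounded coefficients. By mutual singularity, these may be taken nonnegative and with sum one.
\end{proof}

Together with Lemma \ref{l:dense}, this proves Proposition \ref{p:flow}(a).

\begin{proposition}\label{p:succ}
Proposition \ref{p:flow}{\rm(c)} holds. If $t_N$ has an exponent $s$ which is not a depth, then $\nu_\gamma P_{t_N}-\nu_{\Phi_s\gamma}\to0$ in total variation, for every trap $\gamma$.
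\end{proposition}

\begin{proof}
For $s<D(\gamma)$ this is Lemma \ref{l:meta}(b). Otherwise assume, by symmetry, that $B^+(\gamma)<B^-(\gamma)$. Choose $s_1\in(D(\gamma),B^-(\gamma))$ with $s_1<s$, such that no depth lies in $(D(\gamma),s_1]$.

At time $e^{s_1a_N}$, the law of the string is close to a mixture of the measures $\nu_{\gamma'}$, $\gamma'\in\mc Z(D(\gamma))$. Let $\gamma'$ have a weight which does not tend to zero. By Lemma \ref{l:meta}(c), $\gamma'\ge\gamma$.

Let $\gamma''\in\mc Z(D(\gamma))$ satisfy $\gamma''\ge\gamma$. The string started from $\nu_\gamma$ can be coupled below the one started from $\nu_{\gamma''}$, which is still close to $\gamma''$ at this time. Hence $\gamma'\le\gamma''$. Thus $\gamma'$ is the least element required in (c), and its weight tends to one.

We restart from $\nu_{\gamma'}$. The remaining time still has exponent $s$, and $\gamma'$ is deeper than $\gamma$. The argument ends after finitely many steps.
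\end{proof}

\begin{proof}[Proof of Theorem \ref{t:fin}]
Fix $s$. By Proposition \ref{p:ties}, for given ends, $s$ is a.s.\ not a depth. Let $\gamma<\gamma'$ be strictly ordered traps with two given sets of ends. Samples from $\nu_\gamma$ and $\nu_{\gamma'}$ are ordered with probability tending to one. By monotonicity and Proposition \ref{p:succ}, $\Phi_s\gamma\le\Phi_s\gamma'$.

For $a\in\bb R$ and $\epsilon>0$, consider the traps $\gamma$ which have the ends of $f+a$ and lie within $\epsilon$ of $f+a$. Their images $\Phi_s\gamma$ form a non-empty subset of the finite set $\mc Z(s)$. This subset decreases as $\epsilon\downarrow0$, so it is eventually constant. Let $V^-_a(r)\le V^+_a(r)$ be the smallest and the largest height at $r$ of its elements.

By the first paragraph, $V^+_0(r)\le V^-_a(r)$ a.s.\ for $a>0$. By translation invariance, $V^-_a(r)$ has the law of $V^-_0(r)+a$. Therefore
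\[
\bb E\big[\arctan V^+_0(r)-\arctan V^-_0(r)\big]\;\le\;\bb E\big[\arctan(V^-_0(r)+a)-\arctan V^-_0(r)\big]\;\le\;a\;.
\]
Letting $a\downarrow0$, we get $V^+_0(r)=V^-_0(r)$ a.s., for all rational $r$. This proves (a). The same computation shows that $\Phi_s(f\pm a)(r)\to\Phi_sf(r)$ in probability as $a\downarrow0$.

For (b), fix $a>0$ and choose traps $\gamma^\pm$ close to $f\pm a$, such that $\Phi_s\gamma^\pm=\Phi_s(f\pm a)$. With probability tending to one, $\eta^N$ lies between samples from $\nu_{\gamma^-}$ and $\nu_{\gamma^+}$. By Proposition \ref{p:succ},
\[
\Phi_s(f-a)-o(1)\;\le\;\hat X^N_{t_N}\;\le\;\Phi_s(f+a)+o(1)\;.
\]
Hence $\hat X^N_{t_N}(r)\to\Phi_sf(r)$ in probability, for every $r$. By Proposition \ref{p:mix}, $\hat X^N_{t_N}$ is uniformly close to an element of the finite set $\mc Z(s)$, so the convergence is uniform. It holds in probability on the space where $\LL_N\to\LL$, and the joint convergence follows.
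\end{proof}

The construction of $\Phi$ involves only the order of paths and differences of lengths. By (L2), for every affine function $\xi$,
\begin{equation}\label{aff}
\Phi_s(f+\xi)\quad\text{has the law of}\quad\Phi_sf+\xi\;.
\end{equation}
For the same reason, $\Phi$ commutes with the scaling in (L2).

\section{The half-line}\label{s8}

We first bound the displacement, uniformly along the string and in time. The barrier is built by Lipschitz percolation, as in \cite{DDS} for pinned interfaces. In this section probabilities refer to both the environment and the dynamics.

\begin{proposition}\label{p:pin}
For each $\epsilon>0$ there is $K_0$ such that, for all $s>0$ and $r\ge0$,
\[
\limsup_N\ \bb P\Big[\sup_{t\le e^{sa_N}}\ \sup_{r\le r'\le r+s^3}|\hat X_t(r')|>K_0s^2\Big]\;\le\;\epsilon\;.
\]
The same bound holds for the string on $[0,L]$ started from the flat configuration, for every $L$.
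\end{proposition}

\begin{proof}
By changing $N$, it is enough to prove the bound for a single $s_0\le1$, on windows of length one. By symmetry we only bound $\hat X$ from above. Round $N$ and $\varrho N^{2/3}$ to even integers, so that integer translations of the rescaled picture preserve the lattice.

For $(k,j)\in\bb Z^2$, let $Y^{k,j}$ be the string on $[k-1,k+1]$ with frozen ends, started from a lattice approximation of the profile $j+4|r-k|$. Call $(k,j)$ \emph{open} if $\hat Y^{k,j}$ stays within $1/2$ of this profile up to time $e^{s_0a_N}$. This event depends only on the weights and the clocks within distance one of the profile. The open sites thus form a translation invariant field with a bounded range of dependence.

By Lemma \ref{l:dense}, there are traps strictly above and strictly below the profile, within distance $1/4$ of it. By Lemma \ref{l:meta}(a) and monotonicity, they confine $\hat Y^{k,j}$ up to time $e^{ca_N}$, where $c>0$ depends only on $\LL$. For $s_0$ small and $N$ large, a site is therefore open with probability as close to one as we wish.

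By \cite{LSS}, the open sites then dominate a Bernoulli field of density close to one. By \cite{DDGHS}, there is a random function $j:\bb Z\to\{1,2,\dots\}$ such that $|j(k+1)-j(k)|\le1$, all sites $(k,j(k))$ are open, and $j(k)$ has an exponential tail, uniformly in $k$ and $N$.

Consider a finite string, extended outside its interval by the frozen flat configuration. We claim that it stays below $Y^{k,j(k)}$ on $[k-1,k+1]$, for all $k$, up to time $e^{s_0a_N}$. This holds initially. Jumps in the interior of the interval preserve the order, and the frozen parts lie below all the auxiliary strings. At the ends $k\pm1$, the neighboring bounds give $\hat X\le j(k\pm1)+1/2<j(k)+4$. The claim follows by induction on the jumps.

Hence $\hat X\le j(k)+5$ on $[k-1,k+1]$. This bound does not depend on the length of the string, so it passes to the half-line.
\end{proof}

By Theorem \ref{t:fin}, the paths $\Gamma^L_s$ satisfy the same estimate, uniformly in $L$.

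\begin{lemma}\label{l:tight}
For each $s$, the family $(\Gamma^L_s)_L$ is tight for the uniform convergence on compact sets. If it converges in probability, the limit is locally a geodesic.
\end{lemma}

\begin{proof}
Fix $R$. With probability close to one, uniformly in $L$, the path $\Gamma^L_s$ is bounded on $[0,R]$ by a constant. Apply Lemma \ref{l:link}, with $m=1$, to its restriction to an interval $J\subset[0,R]$ and to a geodesic with the same ends. If the restriction is not a geodesic, the depth of $\Gamma^L_s$ is at most $C|J|^{1/4}$.

Since this depth exceeds $s$, the path $\Gamma^L_s$ is a geodesic on all intervals shorter than $(s/C)^4$, where $C$ does not depend on $L$. Bounded paths with this property form a compact set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $t_N$ have exponent $s$ and fix $\epsilon>0$. By Proposition \ref{p:pin}, there is $K_1$, independent of $L$, such that for $N$ large $|\hat X_t(L)|\le K_1-1$ for all $t\le t_N$, with probability at least $1-\epsilon$. On this event, the restriction of $X$ to $[0,L]$ lies between the two finite strings started from the profiles $\pm K_1r/L$.

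By Theorem \ref{t:fin}, at time $t_N$ these strings converge to paths $\Gamma^{L,\pm}_s$. By monotonicity, $\Gamma^{L,-}_s\le\Gamma^L_s\le\Gamma^{L,+}_s$. By \eqref{aff}, $\Gamma^{L,\pm}_s$ has the law of $\Gamma^L_s\pm K_1r/L$. Consequently,
\[
\bb E\big[\arctan\Gamma^{L,+}_s(r)-\arctan\Gamma^{L,-}_s(r)\big]\;\le\;2K_1r/L\;.
\]
By Lemma \ref{l:tight} and the same identity in law, both families are tight. It follows that $\Gamma^{L,+}_s-\Gamma^{L,-}_s\to0$ in probability as $L\to\infty$, uniformly on compact sets. For all $R,\delta>0$ we thus have
\[
\lim_{L\to\infty}\ \limsup_{N}\ \bb P\Big[\sup_{r\le R}|\hat X_{t_N}(r)-\Gamma^L_s(r)|>\delta\Big]\;=\;0\;.
\]
Hence $\Gamma^L_s$ is a Cauchy family in probability, and $\hat X_{t_N}$ converges in probability to its limit $\Gamma_s$. This gives the joint convergence. Self-similarity follows from the scaling of $\Phi$, and $\Gamma_s$ is locally a geodesic by Lemma \ref{l:tight}.

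If $\Gamma_s$ vanished on an interval, the geodesic between two rational points of height zero would pass through a third one. By (L4), this has probability zero.

Finally, suppose that $\Gamma_s=\Gamma_{\theta s}$ a.s.\ for some $\theta<1$. By self-similarity, $\Gamma_s=\Gamma_{\theta^ns}$ for all $n$. By Proposition \ref{p:pin}, $\Gamma_{\theta^ns}(r)\to0$ in probability. Then $\Gamma_s=0$, which we have just excluded.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:aging}]
With $N=(\sigma^{-1}\log t)^3$, the times $t$ and $t'$ have exponents $1$ and $\theta$, and (a) follows from Theorem \ref{t:main}. In (b), both copies converge in probability to the same non-zero function $\Gamma_1$ of the landscape.
\end{proof}

\end{document}
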